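\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gin}{Gin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\cube}[1]{\langle #1\rangle}

\begin{document}
\title{The weak Fr\"oberg conjecture and generic forms of large degree}
\author{Claude}
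\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be an ideal of $S=K[x_1,\ldots,x_n]$ generated by forms of degrees $d_1,\ldots,d_r$. Write $\sum F(j)z^j$ for the series $\prod(1-z^{d_i})/(1-z)^n$, cut off at its first nonpositive coefficient. Fr\"oberg conjectured that $\dim_K(S/I)_j=F(j)$ for generic forms. We prove that (i) $\dim_K(S/I)_j\ge F(j)$ for all $j$, for arbitrary forms over an arbitrary field, which is the weak Fr\"oberg conjecture, and (ii) Fr\"oberg's conjecture is asymptotically true in characteristic $0$ when $n$ and $r$ are fixed and the degrees grow in proportion, with exact equality almost up to the first zero of the limiting Hilbert function. Lower bounds follow for graded Betti numbers of generic initial ideals and for linear systems with multiple base points.
\end{abstract}
\maketitle

\section*{Introduction}
The surveys of Peeva and Stillman \cite{PS} and of Fr\"oberg and Lundqvist \cite{FL} collect the open problems on extremal Hilbert functions and syzygies.

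Throughout, $S=K[x_1,\ldots,x_n]$ is a standard graded polynomial ring over a field $K$, and $\mm=(x_1,\ldots,x_n)$. One extreme of the theory is occupied by lexsegment ideals. Murai and Hibi \cite{MH} showed, by shifting and by semicontinuity of ranks, that squarefree lexsegment ideals have the largest graded Betti numbers over every field. The lex-plus-powers conjecture has recently been proved in characteristic $0$ \cite{OAI}. The opposite extreme, occupied by generic ideals, is much less understood.

Fix positive integers $d_1,\ldots,d_r$ and write
\[
\frac{\prod_{i=1}^r(1-z^{d_i})}{(1-z)^n}=\sum_{j\ge0}c_jz^j .
\]
Set $F(j)=c_j$ if $c_0,\ldots,c_j$ are all positive, and $F(j)=0$ otherwise. Fr\"oberg \cite{Fr} conjectured in 1985 that an ideal $I$ generated by generic forms of these degrees satisfies
\[
\dim_K(S/I)_j=F(j)
\]
for all $j$. This is known for $r\le n$, for $n\le 3$ \cite{Fr,An}, and for $r=n+1$ in characteristic $0$ \cite{St}. Further results concern degrees near those of the generators \cite{HL,Au}, large values of $r$ \cite{Ne}, and cases accessible to computation \cite{KY}.

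Fr\"oberg proved that the Hilbert function of $S/I$ is at least $F$ in the lexicographic order. That statement gives no information beyond the first degree in which the two functions differ. The inequality in every degree is called the weak Fr\"oberg conjecture \cite{Ia,Ch}, and to our knowledge it has remained open. We prove it, and we prove the opposite inequality asymptotically.

\bigskip\noindent{\bf Theorem 4.4.} {\em Let $K$ be any field and let $I\subset S$ be generated by any forms of degrees $d_1,\ldots,d_r$. Then $\dim_K(S/I)_j\ge F(j)$ for all $j$.}

\bigskip
Write $[r]=\{1,\ldots,r\}$, and $d_J=\sum_{i\in J}d_i$ for $J\subset[r]$. Given $r>n\ge2$ and positive real numbers $\delta_1,\ldots,\delta_r$, let $\kappa$ be the smallest positive zero of
\[
\phi(x)=\sum_{J\subset[r]}(-1)^{|J|}\max(x-\delta_J,0)^{n-1}.
\]
It exists because $\phi(x)=x^{n-1}$ for small $x>0$ and $\phi(x)=0$ for large $x$.

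\bigskip\noindent{\bf Theorem 5.3.} {\em Let $K$ have characteristic $0$. Let the degrees depend on a parameter $q\to\infty$, with $d_i/q\to\delta_i$, and let $I$ be generated by general forms of these degrees.

{\em (a)} If $x<\kappa$ and $q$ is large, then $\dim_K(S/I)_j=F(j)$ for all $j\le xq$.

{\em (b)} One has $\dim_K(S/I)_j=F(j)+o(q^{n-1})$, uniformly in $j$.}

\bigskip
For instance, for six general forms of degree $d$ in four variables, the predicted top degree of $S/I$ is asymptotic to $\kappa d$ with $\kappa=2.2407\ldots$, and the conjecture holds in all degrees up to $2.24d$ once $d$ is large. We do not prove the full conjecture: the exact values from about $\kappa q$ onward, and for small $d_i$, remain open.

Theorem 4.4 is proved by deforming the generators into commuting matrices of forms whose Koszul complex is acyclic in the given degree. We find these matrices on a product of elliptic curves. There a failure of acyclicity would produce a canonical, hence translation invariant, subobject, and such subobjects are easy to control.

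The use of commuting forms with noncommutative coefficients is borrowed from \cite{OAI}. The repeated tilting is modelled on Liu's stability conditions on products \cite{Liu}, and Li \cite{Li} also studies projective space through products of elliptic curves. The homogeneity argument goes back to Fu, Li and Zhao \cite{FLZ}. Lemma \ref{twist} is a form of the continuous global generation of Pareschi and Popa \cite{PP}, and the bundle $U$ below follows a construction of Eisenbud and Schreyer \cite{ES}. Lemma \ref{stationary} adapts an argument of \cite{Ne,BC}, and Section 5 uses Wong sequences in the manner of \cite{IQS,BJP}.

The paper is arranged as follows. Section 1 introduces cubes of sheaves, and Section 2 constructs a t-structure on their derived category. In Section 3 the truncated Koszul complex is located in this t-structure. The two theorems are proved in Sections 4 and 5. Section 6 applies the first of them to generic initial ideals and to fat points.

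\section{Cubes of sheaves}
Through Section 5 we assume, unless stated otherwise, that $K$ is algebraically closed and that $g=n-1\ge1$. Fix an elliptic curve $C$ and a line bundle $M$ of degree $2$ on $C$. Set
\[
Y=C^g,\qquad L=M\boxtimes\cdots\boxtimes M,\qquad U=M\boxtimes M^2\boxtimes\cdots\boxtimes M^g .
\]
The finite map $\pi\colon Y\to(\mathbb P^1)^g\to\operatorname{Sym}^g\mathbb P^1=\mathbb P^g$ satisfies $\pi^*\mathcal O(1)=L$. Thus forms of degree $d$ are sections of $L^d$. The letters $\alpha,\beta,\gamma$ denote points of $\hat Y=\Pic^0(Y)$, and a \emph{twist} is the tensor product with one of them. Put $w=2^gg!$.

\begin{Lemma}\label{ulrich}
Let $\alpha$ be general.

{\em (a)} The graded $S$-module $\bigoplus_{m\ge0}H^0(Y,U\otimes L^m\otimes\alpha)$ is isomorphic to $S^w$.

{\em (b)} If $m<0$, then $H^p(Y,U\otimes L^m\otimes\alpha)=0$ for $p\ne g$.
\end{Lemma}

\begin{proof}
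The factors of $U\otimes L^m$ have degrees $2(m+1),\ldots,2(m+g)$. By the K\"unneth formula all cohomology vanishes for $-g\le m\le-1$, and only $H^g$ survives for $m<-g$. Hence $\pi_*(U\otimes\alpha)$ is $0$-regular, so the module in (a) is generated in degree $0$. Its Hilbert function is $w\binom{m+g}{g}$, so it is free.
\end{proof}

We use two results of Mukai. First \cite{Mu2}, the Fourier transform $\cS\colon D^b(Y)\to D^b(\hat Y)$ is an equivalence, and the derived fibre of $\cS\cF$ at $\alpha$ is $R\Gamma(Y,\cF\otimes\alpha)$. It interchanges twists with translations, and skyscraper sheaves with shifts of line bundles in $\Pic^0$. An ample line bundle goes to a vector bundle in degree $0$, and the inverse of one to a vector bundle in degree $g$. Second \cite[Theorem 4.17]{Mu1}, a coherent sheaf on an abelian variety that is isomorphic to all its translates is an iterated extension of line bundles in $\Pic^0$.

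An \emph{$r$-cube} is a family $E=(E_J)_{J\subset[r]}$ of coherent sheaves on $Y$ with commuting maps $E_J\to E_{J'}$ for $J'\subset J$. Let $\cD_r$ be the bounded derived category of $r$-cubes, so that $\cD_0=D^b(Y)$. Cubes are coherent modules over the tensor product of $\mathcal O_Y$ with an algebra of finite global dimension. Hence for $E,Q\in\cD_r$ there is a complex $\cG=R\mathcal Hom(E,Q)\in D^b(Y)$ with
\[
\Hom(E\otimes\cL,Q[p])=\Hom(\cL,\cG[p]),
\]
naturally in the line bundle $\cL$.

Let $\cF\in D^b(Y)$ and let $\Delta\subset2^{[r]}$ be a simplicial complex. We write $\cF\cube\Delta$ for the object having $\cF$ at the faces of $\Delta$ and $0$ elsewhere, with identity maps. We write $\cF\cube J$ for the object having $\cF$ at the single place $J$. Then
\begin{equation}\label{adj}
\Hom(\cF\cube{2^J},E)=\Hom(\cF,E_J).
\end{equation}

Let $\cA$ be the heart of a bounded t-structure $(\cD_r^{\le0},\cD_r^{\ge0})$ on $\cD_r$, with cohomology functors $H^p$. Let $\rho\colon K_0(\cD_r)\to\mathbb Q$ be a homomorphism. An object $Z\in\cA$ is \emph{null} if $\rho(Z)=0$. We call the pair $(\cA,\rho)$ \emph{good} if the following hold.
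\begin{enumerate}
\item[(G$_1$)] $\cA$ is noetherian, $\rho$ has discrete image, and $\rho\ge0$ on $\cA$.
\item[(G$_2$)] $\cA$ and $\rho$ are invariant under twists and under translations of $Y$.
\item[(G$_3$)] If $Z,Z'$ are null, then $\Hom(Z\otimes\alpha,Z')=0$ for general $\alpha$.
\end{enumerate}
We write $\bar\cA$ for the Serre quotient of $\cA$ by the null objects. On nonzero objects of $\bar\cA$ the function $\rho$ is positive.

\begin{Lemma}\label{twist}
Let $(\cA,\rho)$ be good, $e\ge1$, $E\in\cD_r^{\le0}$ and $Q\in\cD_r^{\ge0}$.

{\em (a)} One has $E\otimes L^e\in\cD_r^{\le0}$ and $Q\otimes L^{-e}\in\cD_r^{\ge0}$.

{\em (b)} If $E\otimes L^e\to Q$ is nonzero, then for general $\alpha$ there is a map $\alpha\to L^e$ for which the composite $E\otimes\alpha\to Q$ is nonzero.

{\em (c)} If $Z$ is null, then $H^0(Z\otimes L^e)=0$.
\end{Lemma}

\begin{proof}
Let $\cG=R\mathcal Hom(E,Q)$. By (G$_2$) no fibre of $\cS\cG$ has cohomology in negative degrees. So $\cS\cG$ is locally a complex of vector bundles in degrees $\ge0$, and $\cH^0(\cS\cG)$ is torsion free. Now
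\[
\Hom(E\otimes L^e,Q[p])=\Hom(\cS L^e,\cS\cG[p]),
\]
and $\cS L^e$ is a vector bundle. This group vanishes for $p<0$, which proves (a). For $p=0$ a nonzero element is nonzero on the general fibre $H^0(Y,L^e\otimes\alpha^{-1})\to H^0(Y,\cG\otimes\alpha^{-1})$, which proves (b).

Let $Z'=H^0(Z\otimes L^e)$. By (b) and (G$_1$), $Z'$ is a finite sum of images of twists of $Z$, and so it is null. By (b) and (G$_3$) the canonical map $Z\otimes L^e\to Z'$ is zero. Hence $Z'=0$.
\end{proof}

\begin{Lemma}\label{base}
The heart $\cA_0=\cS^{-1}(\operatorname{Coh}\hat Y)$ and the function $\rho=\chi=\rank\cS(-)$ form a good pair on $\cD_0$.
\end{Lemma}

\begin{proof}
Only (G$_3$) needs comment. Null objects correspond to torsion sheaves on $\hat Y$. A general translate of the support of a torsion sheaf contains none of the finitely many associated points of another sheaf.
\end{proof}

\section{Tilting}
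Fix a rational number $\lambda>1$. Let $r\ge1$ and $d=d_r$, and suppose that a good pair $(\cA,\rho)$ on $\cD_{r-1}$ is given. For $E\in\cD_r$ define objects of $\cD_{r-1}$ by
\[
\sa E=(E_{J\cup\{r\}}\otimes L^{-d})_{J\subset[r-1]},\qquad \sbb E=(E_J)_{J\subset[r-1]} .
\]
They come with a map $\mu\colon\sa E\otimes L^d\to\sbb E$. Write $(A,0)$ and $(0,B)$ for the objects with the indicated values of $\sa$ and $\sbb$. There is a triangle $(0,\sbb E)\to E\to(\sa E,0)$, and
\[
\Hom((0,B),(A,0)[p])=0,\quad \Hom((A,0),(0,B)[p])=\Hom(A\otimes L^d,B[p-1]).
\]
For $A,B\in\cA$ the last group vanishes when $p\le0$, by Lemma \ref{twist}(a). This is the hypothesis of the gluing lemma \cite[Lemma 2.1]{CP}, which provides a bounded t-structure on $\cD_r$ for which $\sa$ and $\sbb$ are t-exact. Its heart $\cB$ is the category of pairs $(A,B)$ of objects of $\cA$ equipped with a morphism $\mu\colon A\otimes L^d\to B$. It is noetherian, and we write $H^p_\cB$ for its cohomology functors.

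For $A'\subset A$ let $\mu(A')\subset B$ be the image of $H^0(A'\otimes L^d)$. The subobjects of $(A,B)$ are the pairs $(A',B')$ with $\mu(A')\subset B'$. By Lemma \ref{twist}(c), $\mu(A')=0$ if $A'$ is null. Define
\[
\rho'(E)=\rho(\sbb E)-\lambda\rho(\sa E).
\]
Let $\cT\subset\cB$ consist of the objects all of whose quotients $(A'',B'')$ with $B''\ne0$ satisfy $\rho'<0$. This class is closed under quotients and extensions. Since $\cB$ is noetherian, $(\cT,\cT^\perp)$ is a torsion pair, where $\cT^\perp$ consists of the objects having no nonzero subobject in $\cT$. Note that $(A,0)\in\cT$ and $(0,B)\in\cT^\perp$.

\begin{Lemma}\label{torsion}
{\em (a)} One has $\rho'\le0$ on $\cT$, with equality only for the objects $(Z,0)$ with $Z$ null.

{\em (b)} If $(A,B)\in\cT^\perp$, then $A$ has no nonzero null subobject, and
\[
\rho(\mu(A'))\ge\lambda\rho(A')\qquad\text{for all }A'\subset A.
\]
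\end{Lemma}

\begin{proof}
Part (a) is clear. A null subobject $Z\subset A$ gives a subobject $(Z,0)\in\cT$, so $Z=0$. Suppose that the inequality in (b) fails, and choose a counterexample $A'$ with $\rho(A')$ minimal. Let $(A'',B'')$ be a quotient of $G=(A',\mu(A'))$ with $B''\neq0$. Then $\mu(A'')=B''$, so $A''$ is not null. By minimality the kernel of $G\to(A'',B'')$ has $\rho'\ge0$, whence $\rho'(A'',B'')<0$. Thus $0\ne G\in\cT$, a contradiction.
\end{proof}

Tilting at this torsion pair \cite{HRS} gives a bounded t-structure on $\cD_r$ with
\begin{align*}
\cD_r^{\ge0}&=\{E: H^p_\cB E=0\text{ for }p<0,\ H^0_\cB E\in\cT^\perp\},\\
\cD_r^{\le0}&=\{E: H^p_\cB E=0\text{ for }p>1,\ H^1_\cB E\in\cT\}.
\end{align*}
Call its heart $\cA'$. The functors $B\mapsto(0,B)$ and $\iota\colon A\mapsto(A,0)[-1]$ are fully faithful and t-exact for it.

\begin{Lemma}\label{good}
The pair $(\cA',\rho')$ is good.
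\end{Lemma}

\begin{proof}
Property (G$_2$) is inherited, because a translate of $L$ is a twist of $L$. Lemma \ref{torsion} shows that $\rho'\ge0$ on $\cA'$, and that a null object $N\in\cA'$ lies in an exact sequence
\begin{equation}\label{nullseq}
0\to H^0_\cB N\to N\to\iota Z\to0
\end{equation}
with $Z$ null.

We show that a chain $N_1\subset N_2\subset\cdots\subset E$ in $\cA'$ is stationary. Since $\rho'$ is discrete, after dividing by a member of the chain we may assume that all $N_i$ are null. We may also assume that the subobjects $H^0_\cB N_i$ of $H^0_\cB E$ are all equal. Then $H^0_\cB(N_i/N_1)$ embeds in $H^1_\cB N_1$, which has the form $(Z,0)$. So it lies in $\cT\cap\cT^\perp$ and is zero. Thus $N_i/N_1=\iota Z_i$ for a chain $Z_1\subset Z_2\subset\cdots$ in $\cA$.

The functor $\iota$ has a right adjoint, which sends an object $G$ to the cone of $\sa G\to\sbb G\otimes L^{-d}$. Since $\iota$ is t-exact, its restriction to the hearts has a right adjoint $\iota^!$. The monomorphisms $\iota Z_i\to E/N_1$ correspond to monomorphisms $Z_i\to\iota^!(E/N_1)$. Hence the chain is stationary, and (G$_1$) holds.

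We next claim that a null object $N$ has a finite filtration whose factors are of three kinds:
\begin{enumerate}
\item[(i)] $\iota Z$ with $Z$ null;
\item[(ii)] $(0,Z)$ with $Z$ null;
\item[(iii)] simple objects of $\cA'$ of the form $(A,B)\in\cT^\perp$, with $\mu(A)=B$ and $\rho(A)>0$.
\end{enumerate}
The additive function $\sigma(N)=\rho(\sa N)$ is nonnegative on null objects by (\ref{nullseq}), and we use induction on it. If $\sigma(N)=0$, then $H^0_\cB N$ is of kind (ii) by Lemma \ref{torsion}(b), and we are done.

If $\sigma(N)>0$, it suffices to find a subquotient of kind (iii). Take a subquotient with the least positive value of $\sigma$, and divide it by its largest subobject with $\sigma=0$. Call the result $N'$, and write $H^0_\cB N'=(A,B)$. Then $R=(A,\mu(A))$ is a nonzero subobject of $N'$ in $\cA'$. A proper quotient of $R$ has $\sigma=0$ and $H^1_\cB=0$, so it is of kind (ii). But every map $R\to(0,Z)$ is zero. Hence $R$ is simple, and the claim follows.

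It is now enough to check (G$_3$) for pairs of factors. For two factors both of kind (i), or both of kind (ii), it is inherited from $\cA$. Factors of different kinds have no nonzero maps between them. For (i) and (ii) this follows from the formulas for $\Hom$ above and Lemma \ref{twist}(c), and otherwise from simplicity and the values of $\sigma$.

Finally let $R=(A,B)$ and $R'$ be of kind (iii). The set of $\alpha$ with $\Hom(R\otimes\alpha,R')\ne0$ is closed, by semicontinuity. Suppose that it is all of $\hat Y$. Then all twists of $R$ are isomorphic. So each $\cS(A_J)$ is translation invariant, and by Mukai's results $A$ has finite support. A section of $L^d$ vanishing nowhere on this support gives $A\cong A\otimes L^d$. Hence $\rho(B)\le\rho(A)$, which contradicts $\rho(B)=\lambda\rho(A)>\rho(A)$.
\end{proof}

Starting from Lemma \ref{base} we obtain good pairs $(\cA_i,\rho)$ on $\cD_i$ for $0\le i\le r$. These are the t-structures used from now on.

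\begin{Lemma}\label{place}
Let $J\subset[r]$.

{\em (a)} The functor $\cD_0\to\cD_r$, $\cF\mapsto(\cF\otimes L^{d_J})\cube J[-|J|]$, is t-exact and multiplies $\rho$ by $\lambda^{|J|}$.

{\em (b)} If $Q\in\cD_r^{\ge0}$, then the cohomology sheaves $\cH^p(Q_J)$ vanish for $p<|J|-g$.
\end{Lemma}

\begin{proof}
The functor in (a) is a composite of functors $\iota$ and $B\mapsto(0,B)$.

For (b) we prove by induction on $r$ that
\[
\cF\cube{2^J}\in\cD_r^{\le e-|J|}
\]
for each sheaf $\cF$ with support of dimension at most $e$. For $r=0$ this is the vanishing of cohomology above the dimension. If $r\notin J$, use the functor $B\mapsto(0,B)$.

Let $r\in J$, and put $E=\cF\cube{2^J}$ and $c=e-|J|+1$. By induction $\sa E$ and $\sbb E$ lie in $\cD_{r-1}^{\le c}$. Choose a section $s$ of $L^d$ that is a nonzerodivisor on $\cF$. The cone of $s\colon\sa E\to\sbb E$ is $(\cF/s\cF)\cube{2^{J\setminus\{r\}}}$, which lies in $\cD_{r-1}^{\le c-1}$. Hence for each quotient $(A'',B'')$ of $H^c_\cB E$ the map $s\colon A''\to B''$ is an epimorphism. If $B''\ne0$, then $A''$ is not null, and $\rho'(A'',B'')\le(1-\lambda)\rho(A'')<0$. So $H^c_\cB E\in\cT$, that is, $E\in\cD_r^{\le c-1}$.

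By (\ref{adj}) it follows that $H^p(Y,Q_J\otimes\cL)=0$ for $p<|J|-g$ and all line bundles $\cL$. Taking $\cL$ sufficiently ample gives (b).
\end{proof}

\section{Truncated Koszul complexes}
For $j\ge0$ consider the threshold complex $\Delta_j=\{J\subset[r]:d_J\le j\}$, and set
\[
X_r(j)=(U\otimes L^j)\cube{\Delta_j}.
\]
Set $X_r(j)=0$ for $j<0$. Then $\sa X_r(j)=X_{r-1}(j-d_r)$ and $\sbb X_r(j)=X_{r-1}(j)$. Consequently
\begin{equation}\label{series}
\sum_{j\ge0}\rho(X_r(j))z^j=w\,\frac{\prod_{i=1}^r(1-\lambda z^{d_i})}{(1-z)^n}.
\end{equation}

\begin{Lemma}\label{homog}
Let $k\ge0$. Write $\cN=U\otimes L^k$, $\Delta=\Delta_k$, $X=X_r(k)$ and $Q=H^0(X)$, and suppose that $Q\neq0$. Let $T^\bullet$ be a cohomological functor on $\cD_r$ such that
\begin{enumerate}
\item[(i)] for each $E$ one has $T^p(E)=0$ for $p\ll0$, and the vanishing of $T^p(E)$ is unaffected by twisting $E$;
\item[(ii)] $T^p(\cN\cube J)=0$ for $J\notin\Delta$ and $p<g-|J|$;
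\item[(iii)] $T^p(Q)=0$ for $p<0$.
\end{enumerate}
Then $T^p(X)=0$ for $p<0$.
\end{Lemma}

\begin{proof}
For $J\in\Delta$ the bundle $\cN\otimes L^{-d_J}$ is ample, so $\cN\cube J\in\cA_r[|J|]$ by Lemma \ref{place}(a). Thus $X\in\cD_r^{\le0}$, and there is a nonzero canonical map $X\to Q$. Moreover $X/\cN\cube\emptyset\in\cD_r^{\le-1}$. So the restriction of this map to $\cN\cube\emptyset$ is nonzero, and by (\ref{adj}) so is $\cN\to Q_\emptyset$.

For $y\in Y$ the autoequivalence $E\mapsto t_y^*E\otimes\cN\otimes t_y^*\cN^{-1}$ is t-exact by (G$_2$), and it fixes $X$. Therefore it fixes $Q$. By Mukai's theorem, every cohomology sheaf of every $Q_J$ is an iterated extension of twists of $\cN$.

Let $Q|_\Delta$ be obtained from $Q$ by putting $0$ at the places outside $\Delta$. The cone of $Q|_\Delta\to Q$ is an iterated extension of the objects $Q_J\cube J$ with $J\notin\Delta$. By Lemma \ref{place}(b), it is thus an iterated extension of twists of $\cN\cube J[-m]$ with $J\notin\Delta$ and $m\ge|J|-g$. By (i) and (ii) its $T^p$ vanishes for $p<0$. With (iii) we obtain
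\begin{equation}\label{restricted}
T^p(Q|_\Delta)=0\qquad(p<0).
\end{equation}

All twists of $\cN\cube\emptyset$ lie in $\cA_r$, so $\Hom(\cN\otimes\alpha,Q_\emptyset[p])=0$ for $p<0$. Since the lowest cohomology sheaf of $Q_\emptyset$ contains a twist of $\cN$, there are no cohomology sheaves in negative degrees. Hence $\cN\to\cH^0(Q_\emptyset)$ is nonzero. A nonzero map between twists of $\cN$ is an isomorphism, so this map is injective and its cokernel is again an iterated extension of twists of $\cN$. Thus the cone of $\cN\to Q_\emptyset$ is an iterated extension of twists of $\cN[-m]$ with $m\ge0$.

The structure maps $Q_J\to Q_\emptyset$ give a factorization
\[
X=\cN\cube\Delta\longrightarrow Q|_\Delta\longrightarrow Q_\emptyset\cube\Delta
\]
of the map induced by $\cN\to Q_\emptyset$. The cone of the composite is an iterated extension of twists of $X[-m]$ with $m\ge0$. Let $p$ be the least integer with $T^p(X)\ne0$, if there is one. Then $T^{p-1}$ of this cone vanishes, so $T^p(X)\to T^p(Q|_\Delta)$ is injective. By (\ref{restricted}), $p\ge0$.
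\end{proof}

\begin{Corollary}\label{heart}
Suppose that the coefficients of {\em (\ref{series})} are positive in degrees $0,\ldots,k$. Then $H^0(X_r(k))\ne0$. If moreover no $d_J$ satisfies $k<d_J\le k+g$, then $X_r(k)\in\cA_r$.
\end{Corollary}

\begin{proof}
We show by induction on $r$ that, for $0\le j\le k$, the object $H^p(X_r(j))$ is null exactly when $p\neq0$. This is clear for $r=0$. The hypothesis passes from $r$ to $r-1$, since $1/(1-\lambda z^{d_r})$ has nonnegative coefficients.

By induction both components of $H^p_\cB X_r(j)$ are null for $p\ne0$. Hence $H^p(X_r(j))$ is null for $p\ne0,-1$. Since $\rho(X_r(j))>0$, the object $H^0(X_r(j))$ is not null. Now apply Lemma \ref{homog} in degree $j$, with $T^p(E)$ the image of $H^p(E)$ in $\bar\cA_r$. Condition (ii) holds by Lemmas \ref{place}(a) and \ref{ulrich}(b). So $H^{-1}(X_r(j))$ is null, and the induction is complete.

Under the additional hypothesis, $U\otimes L^{k-d_J}$ is the inverse of an ample bundle for each $J\notin\Delta_k$. Then Lemma \ref{homog} applies to $T^p=H^p$ itself.
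\end{proof}

\section{The lower bound}
In the next two lemmas we work in a $K$-linear abelian category with an additive function $\rho$ that takes positive integer values on nonzero objects. After rescaling $\rho$, each $\bar\cA_i$ is such a category.

\begin{Lemma}\label{pencil}
Let $f,u\colon A\to B$ be morphisms and $\nu=\rho(\Ker f)$. Let $Z_m\subset A^m$ be the object of chains $(v_1,\ldots,v_m)$ with $fv_1=0$ and $fv_{i+1}=uv_i$.

{\em (a)} One has $\rho(\Ker(f-cu))\le\nu$ for all but finitely many $c\in K$.

{\em (b)} If $\rho(\Ker(f-cu))\ge\nu$ for all $c$, then each projection $Z_{m+1}\to Z_m$ is an epimorphism.
\end{Lemma}

\begin{proof}
For a monic polynomial $P$ of degree $m$ consider the map $f\otimes1-u\otimes x$ on $A\otimes K[x]/(P)$. In the basis $1,\ldots,x^{m-1}$ any two such maps agree on $A^{m-1}$. Comparing $x^m$ with a polynomial having distinct roots $c_1,\ldots,c_m$ gives
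\[
\Bigl|\rho(Z_m)-\sum_{i=1}^m\rho(\Ker(f-c_iu))\Bigr|\le\rho(A).
\]
The exact sequences $0\to Z_{m'}\to Z_{m+m'}\to Z_m$ show that $\rho(Z_m)$ is subadditive, and so at most $m\nu$. This proves (a). In (b) we get $\rho(Z_m)\ge m\nu-\rho(A)$ for all $m$. Subadditivity then forces $\rho(Z_m)=m\nu$, and the assertion follows.
\end{proof}

Call a nonempty subset of a vector space \emph{large} if it contains all but finitely many points of each line that meets it. A large set spans the space, and a finite intersection of large sets is large. By Lemma \ref{pencil}(a), the members of a linear family of morphisms that minimize $\rho(\Ker)$ form a large set.

\begin{Lemma}\label{stationary}
Let $\cL\subset\Hom(A,B)$ be a subspace, and write $\cL A'=\sum_{h\in\cL}h(A')$. Let $N\ge1$, and suppose that
\[
\rho(\cL A')\ge(N+\rho(A))\rho(A')
\]
for all $A'\subset A$. Then there is a monomorphism $(h_1,\ldots,h_N)\colon A^N\to B$ with all $h_i\in\cL$.
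\end{Lemma}

\begin{proof}
Let $\nu_t$ be the minimum of $\rho(\Ker(h_1,\ldots,h_t))$, and let $a_t=\nu_t-\nu_{t-1}$. Call a tuple optimal if it and all its subtuples attain these minima. The optimal $t$-tuples form a large set. For such a tuple, the projection of the kernel to any one coordinate has $\rho=a_t$. It follows that $a_t\le a_{t+1}\le\rho(A)$.

Suppose that $\nu_N>0$. Then $a_N>0$, so $a_t=a_{t+1}=a>0$ for some $t$ with $N\le t<N+\rho(A)$. Take an optimal $(t+1)$-tuple. Let $Z$ be its kernel, and let $A_i\subset A$ be the $i$th projection of $Z$.

For $i\ne j$ the projection of $Z$ to the two coordinates $i,j$ has $\rho=\nu_{t+1}-\nu_{t-1}=2a$, so it equals $A_i\oplus A_j$. Replace the two entries $h_i,h_j$ by the single entry $h_i+h_j$. The kernel of the resulting $t$-tuple then has $\rho=\nu_{t-1}+\rho(A_i\cap A_j)$. This is at least $\nu_t$, so $A_i=A_j$.

Thus all $A_i$ equal one object $A'\ne0$, and $h_{t+1}A'\subset h_1A'+\cdots+h_tA'$. Now $A'$ is also the first projection of $\Ker(h_1,\ldots,h_t)$, so it does not depend on $h_{t+1}$. Letting $h_{t+1}$ run through a large set gives $\rho(\cL A')\le t\rho(A')$, a contradiction.
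\end{proof}

Let $\cV$ be a nonzero direct sum of line bundles in $\hat Y$, and let $\varphi\colon\cV\to\cV\otimes L^{d_r}$. Define an exact functor $\Psi_\varphi\colon\cD_r\to\cD_{r-1}$ by taking the cone of
\[
\mu\circ\varphi\colon\sa E\otimes\cV\to\sbb E\otimes\cV .
\]

\begin{Lemma}\label{matrix}
For each $E\in\cD_r^{\ge0}$ there are $\cV$ and $\varphi$ with $\Psi_\varphi E\in\cD_{r-1}^{\ge0}$.
\end{Lemma}

\begin{proof}
Let $d=d_r$ and $H^0_\cB E=(A,B)\in\cT^\perp$. We need $A\otimes\cV\to B\otimes\cV$ to be a monomorphism. By Lemma \ref{torsion}(b) it suffices to achieve this in $\bar\cA_{r-1}$, where we now work.

For $A'\subset A$ let $\mu_\gamma(A')\subset B$ be the sum of the images of $A'\otimes\gamma$ under all maps $\gamma\to L^d$. Let $\Gamma_m\subset\hat Y$ be the finite group of $m!$-torsion points, and set
\[
e_m(A')=\rho\Bigl(\sum_{\gamma\in\Gamma_m}\mu_\gamma(A')\Bigr)-\lambda\rho(A').
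\]
These functions are submodular, so each has a largest minimizer. They increase with $m$, and their minima are nonpositive and lie in a discrete set. Hence the minima are eventually constant. From then on the largest minimizers decrease, so they are eventually equal to some $A'$. The union of the $\Gamma_m$ is dense. By Lemma \ref{twist}(b), the sum in $e_m(A')$ therefore equals $\mu(A')$ for large $m$. Lemma \ref{torsion}(b) now shows that $e_m\ge0$ for some $m$. Fix this $m$ and put $\Gamma=\Gamma_m$.

Let $\cV_0=\bigoplus_{\alpha\in\Gamma}\alpha$, and let $\cL_0$ be the space of maps $A\otimes\cV_0\to B\otimes\cV_0$ induced by $\Hom(\cV_0,\cV_0\otimes L^d)$. If $G\subset A\otimes\cV_0$ has projections $A_\alpha\otimes\alpha$, then
\[
\rho(\cL_0G)-\lambda\rho(G)\ge\sum_{\beta\in\Gamma}\rho\Bigl(\sum_{\alpha\in\Gamma}\mu_{\alpha\beta^{-1}}(A_\alpha)\Bigr)-\lambda\sum_{\alpha\in\Gamma}\rho(A_\alpha).
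\]
The right side is a submodular function of the family $(A_\alpha)$, invariant under translation of the index. So the sum of the translates of a minimizer is a minimizer. This is a constant family, and on a constant family the value is $|\Gamma|e_m\ge0$. Hence $\rho(\cL_0G)\ge\lambda\rho(G)$ for all $G$.

Apply Lemma \ref{stationary} to the space $\cL_0^N$ of maps $A\otimes\cV_0\to(B\otimes\cV_0)^N$. Since $\lambda>1$, its hypothesis holds for large $N$. We may then take $\cV=\cV_0^N$.
\end{proof}

\begin{Theorem}\label{lower}
Let $K$ be any field and let $I\subset S$ be generated by any forms $f_1,\ldots,f_r$ of degrees $d_1,\ldots,d_r$. Then $\dim_K(S/I)_j\ge F(j)$ for all $j$.
\end{Theorem}

\begin{proof}
We may extend $K$, and we may adjoin a variable to $S$ and to $I$. So assume that $K$ is algebraically closed and $n\ge2$. Let $c_0,\ldots,c_k>0$. We must show that $\dim_K(S/I)_k\ge c_k$.

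Choose $\lambda>1$ so close to $1$ that Corollary \ref{heart} applies. Then $Q=H^0(X)\ne0$, where $X=X_r(k)$. Applying Lemma \ref{matrix} $r$ times, we find maps $\varphi_i\colon\cV_i\to\cV_i\otimes L^{d_i}$ such that $\Psi=\Psi_{\varphi_1}\cdots\Psi_{\varphi_r}$ sends $Q$ into $\cD_0^{\ge0}$. Put $\cV=\cV_1\otimes\cdots\otimes\cV_r$. Then
\[
\Psi(\cF\cube J)=\cF\otimes L^{-d_J}\otimes\cV[|J|].
\]
Let $T^p(E)$ be the stalk of $\cH^p(\cS\Psi E)$ at the generic point of $\hat Y$. By Lemma \ref{ulrich}(b) this functor satisfies the hypotheses of Lemma \ref{homog}. Hence $H^p(Y,\Psi X\otimes\beta)=0$ for $p<0$ and general $\beta$.

The complex $\Psi X$ has the term $U\otimes L^{k-d_J}\otimes\cV$ in degree $-|J|$ for each $J\in\Delta_k$, and these terms have no higher cohomology. By Lemma \ref{ulrich}(a),
\[
\bigoplus_{m\ge0}H^0(Y,U\otimes L^m\otimes\cV\otimes\beta)\cong S^N,\qquad N=w\rank\cV .
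\]
The $\varphi_i$ act on different tensor factors of $\cV$, so they are commuting endomorphisms of this module. What we have shown is that their Koszul complex is acyclic in degree $k$. Its $H_0$ then has dimension $Nc_k$ in that degree.

Now let $(\varphi_1,\ldots,\varphi_r)$ vary in the vector space $\prod_i\Hom(\cV_i,\cV_i\otimes L^{d_i})$. The endomorphisms still commute, and acyclicity is an open condition. So $H_0$ has dimension $Nc_k$ at the general point, and at least $Nc_k$ at every point. At the point $\varphi_i=f_i\cdot\mathrm{id}$ it is $(S/I)_k^N$, and the inequality follows.
\end{proof}

\section{Generic forms of large degree}
In this section $K$ has characteristic $0$. We replace the matrices of Lemma \ref{matrix} by single forms, at the cost of a small loss in degree.

\begin{Lemma}\label{wong}
Let $A,B$ be $S$-modules with an $S$-linear map $\mm^d\otimes_SA\to B$, written as a product, and let $f\in S_d$. Suppose that, for every $u\in S_d$, every chain $v_1,\ldots,v_p\in A$ with $fv_1=0$ and $fv_{i+1}=uv_i$ can be prolonged. Set $V^0=0$, $W^p=\mm^dV^p$ and $V^{p+1}=f^{-1}(W^p)$. Then $\mm^{p^2}W^p\subset fA$ for all $p$.
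\end{Lemma}

\begin{proof}
The submodules $V^p$ and $W^p$ increase with $p$. Put $\bar V^p=V^p/V^{p-1}$ and $\bar W^p=W^p/W^{p-1}$, so that $f$ induces an injection $\bar V^{p+1}\to\bar W^p$. We construct $S$-linear maps
\[
\psi_p\colon\mm^{(p-1)(d+1)}\otimes_SV^1\to\bar V^p
\]
with two properties.
\begin{enumerate}
\item[(i)] The image of $\psi_p$ contains $\mm^{p-1}\bar V^p$.
\item[(ii)] For $u\in S_d$, $h\in\mm^{p-1}$ and $v\in V^1$, the element $\psi_p(u^{p-1}h\otimes v)$ is the class of the last term of a chain $hv=v_1,\ldots,v_p$ for $u$.
\end{enumerate}
Let $\psi_1$ be the identity, and suppose that $\psi_p$ is given. Put $a=(p-1)(d+1)$. The kernel of $\mm^d\otimes_S\mm^a\to\mm^{d+a}$ is $\Tor_1(\mm^d,S/\mm^a)$. Since $\mm^d$ has linear syzygies, this kernel vanishes in degrees greater than $d+a$. So $\mm^{p(d+1)}$ is identified with $\mm(\mm^d\otimes_S\mm^a)$. Therefore $\psi_p$ and the product induce a map
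\[
\theta\colon\mm^{p(d+1)}\otimes_SV^1\to\bar W^p,
\]
whose image contains $\mm^p\bar W^p$ by (i).

In characteristic $0$ the ideal $\mm^{p(d+1)}$ is spanned by the products $u^ph$ with $u\in S_d$ and $h\in\mm^p$. By (ii), $\theta(u^ph\otimes v)$ is the class of $uv_p$. This equals $fv_{p+1}$, because the chain can be prolonged. Hence the image of $\theta$ lies in $f\bar V^{p+1}$, and $\psi_{p+1}=f^{-1}\theta$ has both properties.

Along the way we have shown that $\mm^pW^p\subset fA+W^{p-1}$. The lemma follows, since $p+(p-1)+\cdots+1\le p^2$.
\end{proof}

For $f\in S_{d_r}$ we write $\Psi_f$ for the functor of Section 4 with $\cV=\mathcal O_Y$.

\begin{Lemma}\label{scalar}
Let $E\in\cD_r^{\ge0}$. Suppose that $\rho$ takes values in $\varepsilon\mathbb Z$ on $\cD_{r-1}$, where $\varepsilon>0$. Let $P\ge1$ be an integer with $\varepsilon\lambda^P>\rho(H^0(\sa E))$, and put $\ell=P(g+P^2)$. Then there is $f\in S_{d_r}$ with
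\[
\Psi_f(E)\otimes L^{-\ell}\in\cD_{r-1}^{\ge0}.
\]
\end{Lemma}

\begin{proof}
Let $d=d_r$. For $-\ell\le j\le0$ the objects $\sa E\otimes L^j$ and $\sbb E\otimes L^j$ lie in $\cD_{r-1}^{\ge0}$. Let $A_j$ and $B_j$ be their zeroth cohomology objects. Then $A=\bigoplus A_j$ and $B=\bigoplus B_j$ are $S$-modules in $\cA_{r-1}$, with a product $\mm^d\otimes_SA\to B$ under which $S_d$ maps $A_j$ to $B_j$. Choose $f\in S_d$ minimizing $\rho$ of the kernel on every $A_j$. We must show that $f$ is a monomorphism on $A_{-\ell}$.

Define $V^p\subset A$ and $W^p\subset B$ as in Lemma \ref{wong}. Lemma \ref{pencil}(b) verifies the hypothesis of that lemma in $\bar\cA_{r-1}$, where we may use elements by the embedding theorem for abelian categories. Hence
\begin{equation}\label{wongeq}
\mm^{p^2}W^p\subset fA\quad\text{in }\bar\cA_{r-1}.
\end{equation}

For $T\subset A_j$ and $0\le e\le-j$, let $T^{[e]}\subset A_{j+e}$ be the image of $H^0(T\otimes L^e)$. Use the same notation in $B$. The functor $H^0(-\otimes L^e)$ is right exact by Lemma \ref{twist}(a). So $(uT)^{[e]}=u(T^{[e]})$ for $u\in S_d$, and by induction $(V^p_j)^{[e]}\subset V^p_{j+e}$.

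Tensor $T$ with the exact Koszul complex
\[
0\to L^{e-g}\to\cdots\to S_1\otimes L^e\to L^{e+1}\to0 .
\]
If $e\ge g$, all terms lie in $\cD_{r-1}^{\le0}$, so $S_1\otimes H^0(T\otimes L^e)\to H^0(T\otimes L^{e+1})$ is an epimorphism. Consequently
\begin{equation}\label{generate}
T^{[e+1]}=S_1T^{[e]}\ \ (e\ge g),\qquad \mu(T^{[-j]})=S_dT^{[-j]}\ \ (-j\ge g).
\end{equation}

Suppose that $T_1=V^1_{-\ell}$ is nonzero. Put $e=g+P^2$ and $j_p=-\ell+(p-1)e$. For $1\le p\le P$ define
\[
T_{p+1}=f^{-1}(S_dT_p^{[e]})\subset V^{p+1}_{j_{p+1}} .
\]
Since $T_p^{[e]}=S_{P^2}T_p^{[g]}$, formula (\ref{wongeq}) gives $fT_{p+1}=S_dT_p^{[e]}$ in $\bar\cA_{r-1}$. Let $G_p=T_p^{[-j_p]}\subset A_0$. Multiplying by $S_{-j_{p+1}}$ and using (\ref{generate}), we find $fG_{p+1}\supset S_dG_p=\mu(G_p)$ in $\bar\cA_{r-1}$. Since $(A_0,B_0)\in\cT^\perp$, Lemma \ref{torsion}(b) gives
\[
\rho(G_{p+1})\ge\lambda\rho(G_p).
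\]
The map $T_1\to\sa E\otimes L^{-\ell}$ is nonzero, hence so is $T_1\otimes L^\ell\to\sa E$, and thus $G_1\ne0$. By Lemma \ref{torsion}(b), $\rho(G_1)\ge\varepsilon$. Therefore $\rho(A_0)\ge\varepsilon\lambda^P$, a contradiction.
\end{proof}

\begin{Theorem}\label{asymptotic}
Let $K$ be any field of characteristic $0$, and fix $r>n\ge2$ and $\delta_1,\ldots,\delta_r>0$. Let $d_i/q\to\delta_i$ as $q\to\infty$, and let $I$ be generated by general forms of degrees $d_1,\ldots,d_r$.

{\em (a)} If $x<\kappa$ and $q$ is large, then $\dim_K(S/I)_j=F(j)$ for all $j\le xq$.

{\em (b)} One has $\dim_K(S/I)_j=F(j)+o(q^{n-1})$, uniformly in $j$.
\end{Theorem}

\begin{proof}
We may assume that $K$ is algebraically closed.

(a) Choose $x'$ with $\max(x,0)<x'<\kappa$, different from all $\delta_J$, and let $k=\lfloor x'q\rfloor$. Uniformly for $j\le k$, the coefficient of $z^j$ in (\ref{series}) is
\[
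\frac{wq^g}{g!}\sum_J(-\lambda)^{|J|}\max(j/q-\delta_J,0)^g+o(q^g),
\]
and it is positive for $j<\min d_i$. Since $\phi>0$ on $(0,x']$, we can fix a rational $\lambda>1$, independent of $q$, such that for large $q$ these coefficients are positive for all $j\le k$. The same estimate gives $c_0,\ldots,c_k>0$. Also no $d_J$ lies in $(k,k+g]$ for large $q$. By Corollary \ref{heart}, $X=X_r(k)$ lies in $\cA_r$. In particular $|J|\le g$ for $J\in\Delta_k$, by Lemma \ref{place}(b).

Apply Lemma \ref{scalar} $r$ times, starting from $X$. Each object that occurs is an iterated extension of at most $2^r$ shifts of objects $(U\otimes L^m)\cube J$ with $|m|=O(q)$. So $\rho(H^0(\sa E))=O(q^g)$ by Lemma \ref{place}(a), while $\varepsilon$ depends only on $\lambda$ and $r$. We may therefore take $P=O(\log q)$ at each step. This yields forms $f_1,\ldots,f_r$ and an integer $\ell=O(\log^3q)$ such that
\[
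\Psi_{f_1}\cdots\Psi_{f_r}(X)\otimes L^{j-k}\in\cD_0^{\ge0}
\]
for $j=k-\ell$. By Lemma \ref{twist}(a) the same holds for all $j\le k-\ell$.

This complex has the terms $U\otimes L^{j-d_J}$ in degrees $-|J|$, for $J\in\Delta_k$. Let $j\ge0$ and twist by a general $\beta$. The terms with $J\notin\Delta_j$ form a quotient complex, whose cohomology lies in the degrees $g-|J|\ge0$ by Lemma \ref{ulrich}(b). Hence the subcomplex indexed by $\Delta_j$ has no cohomology in negative degrees. By Lemma \ref{ulrich}(a), its cohomology is that of $w$ copies of the degree $j$ part of the Koszul complex of $f_1,\ldots,f_r$ on $S$. So this Koszul complex is acyclic in all degrees $j\le k-\ell$. The same is then true for general forms. Since $k-\ell\ge xq$ for large $q$, part (a) follows.

(b) The ratio $\dim_K(S/I)_j/\dim_KS_j$ does not increase with $j$, by Macaulay's theorem. By (a), its value at $j=\lfloor xq\rfloor$ tends to $\phi(x)/x^g$, which is arbitrarily small for $x$ close to $\kappa$. Moreover $(S/I)_j=0$ for $j>d_1+\cdots+d_r$. Since $0\le F(j)\le\dim_K(S/I)_j$ by Theorem \ref{lower}, part (b) follows.
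\end{proof}

\section{Generic initial ideals and fat points}
Let $K$ have characteristic $0$. For $0\le p\le n$, write $F_p$ for the function $F$ formed with $p$ in place of $n$. Let $\Gin(I)$ be the generic initial ideal of $I$ for the reverse lexicographic order. Just as lexsegment ideals bound graded Betti numbers from above, Theorem \ref{lower} bounds those of $\Gin(I)$ from below.

\begin{Corollary}
Let $I$ be generated by a regular sequence of degrees $d_1,\ldots,d_r$. Then for all $i\ge0$ and $j\ge1$ one has
\[
\beta_{i,i+j}(\Gin(I))\ge\sum_{p=1}^n\binom{p-1}{i}\bigl(F_p(j-1)-F_p(j)+F_{p-1}(j)\bigr).
\]
\end{Corollary}

\begin{proof}
Let $h_p$ be the Hilbert function of $S/(\Gin(I),x_{p+1},\ldots,x_n)$. It is also the Hilbert function of $S/I$ modulo $n-p$ general linear forms \cite{Gr}. Thus $h_p\ge F_p$ by Theorem \ref{lower}, with equality for $p=0$ and $p=n$.

The ideal $\Gin(I)$ is strongly stable. Its minimal generators of degree $j$ whose last variable is $x_p$ therefore number $h_p(j-1)-h_p(j)+h_{p-1}(j)$. By the Eliahou--Kervaire formula \cite{EK}, $\beta_{i,i+j}(\Gin(I))$ equals the displayed sum with $h_p$ in place of $F_p$. For $0<p<n$ the coefficients of $h_p(j-1)$ and $h_p(j)$ in this sum are $\binom{p-1}{i}$ and $\binom pi-\binom{p-1}i$. Both are nonnegative, and the inequality follows.
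\end{proof}

In particular, if the Stanley--Reisner ideal $I_\Delta$ is a complete intersection, the same bound holds for the symmetric algebraic shifted complex $\Delta^s$, because $I_{\Delta^s}$ and $\Gin(I_\Delta)$ have the same graded Betti numbers \cite{AHH}.

The last consequence is the weak Fr\"oberg--Iarrobino conjecture \cite{Ia,Ch}.

\begin{Corollary}
Let $P_1,\ldots,P_r$ be points of $\mathbb P^{n-1}$, let $1\le m_i\le k$, and set $d_i=k+1-m_i$. The forms of degree $k$ having multiplicity at least $m_i$ at each $P_i$ form a vector space of dimension at least $F(k)$.
\end{Corollary}

\begin{proof}
By \cite{EI} this space is dual to $(S/(\ell_1^{d_1},\ldots,\ell_r^{d_r}))_k$, where $\ell_i$ is the linear form corresponding to $P_i$. Apply Theorem \ref{lower}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} D. Anick, Thin algebras of embedding dimension three, \emph{J. Algebra} \textbf{100} (1986).
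\bibitem{AHH} A. Aramova, J. Herzog and T. Hibi, Shifting operations and graded Betti numbers, \emph{J. Algebraic Combin.} \textbf{12} (2000).
\bibitem{Au} M. Aubry, S\'erie de Hilbert d'une alg\`ebre de polyn\^omes quotient, \emph{J. Algebra} \textbf{176} (1995).
\bibitem{BJP} M. Bl\"aser, G. Jindal and A. Pandey, A deterministic PTAS for the commutative rank of matrix spaces, \emph{Theory Comput.} \textbf{14} (2018).
\bibitem{BC} A. T. Blomenhofer and A. Casarotti, Nondefectivity of invariant secant varieties, preprint, 2023.
\bibitem{Ch} K. Chandler, The geometric interpretation of Fr\"oberg--Iarrobino conjectures on infinitesimal neighbourhoods of points in projective space, \emph{J. Algebra} \textbf{286} (2005).
\bibitem{CP} J. Collins and A. Polishchuk, Gluing stability conditions, \emph{Adv. Theor. Math. Phys.} \textbf{14} (2010).
\bibitem{ES} D. Eisenbud and F.-O. Schreyer, Betti numbers of graded modules and cohomology of vector bundles, \emph{J. Amer. Math. Soc.} \textbf{22} (2009).
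\bibitem{EK} S. Eliahou and M. Kervaire, Minimal resolutions of some monomial ideals, \emph{J. Algebra} \textbf{129} (1990).
\bibitem{EI} J. Emsalem and A. Iarrobino, Inverse system of a symbolic power I, \emph{J. Algebra} \textbf{174} (1995).
\bibitem{Fr} R. Fr\"oberg, An inequality for Hilbert series of graded algebras, \emph{Math. Scand.} \textbf{56} (1985).
\bibitem{FL} R. Fr\"oberg and S. Lundqvist, Questions and conjectures on extremal Hilbert series, \emph{Rev. Un. Mat. Argentina} \textbf{59} (2018).
\bibitem{FLZ} L. Fu, C. Li and X. Zhao, Stability manifolds of varieties with finite Albanese morphisms, \emph{Trans. Amer. Math. Soc.} \textbf{375} (2022).
\bibitem{Gr} M. Green, Generic initial ideals, in \emph{Six Lectures on Commutative Algebra}, Birkh\"auser, 1998.
\bibitem{HRS} D. Happel, I. Reiten and S. Smal\o, Tilting in abelian categories and quasitilted algebras, \emph{Mem. Amer. Math. Soc.} \textbf{120} (1996).
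\bibitem{HL} M. Hochster and D. Laksov, The linear syzygies of generic forms, \emph{Comm. Algebra} \textbf{15} (1987).
\bibitem{Ia} A. Iarrobino, Inverse system of a symbolic power III: thin algebras and fat points, \emph{Compositio Math.} \textbf{108} (1997).
\bibitem{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, Non-commutative Edmonds' problem and matrix semi-invariants, \emph{Comput. Complexity} \textbf{26} (2017).
\bibitem{KY} M. Kudo and K. Yokoyama, Specialization of Gr\"obner bases and a criterion for Moreno-Soc\'ias' conjecture, arXiv:2611.39419.
\bibitem{Li} C. Li, Existence of stability conditions on every projective manifold, preprint, 2026.
\bibitem{Liu} Y. Liu, Stability conditions on product varieties, \emph{J. Reine Angew. Math.} \textbf{770} (2021).
\bibitem{Mu1} S. Mukai, Semi-homogeneous vector bundles on an abelian variety, \emph{J. Math. Kyoto Univ.} \textbf{18} (1978).
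\bibitem{Mu2} S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, \emph{Nagoya Math. J.} \textbf{81} (1981).
\bibitem{MH} S. Murai and T. Hibi, Algebraic shifting and graded Betti numbers, \emph{Trans. Amer. Math. Soc.} \textbf{361} (2009).
\bibitem{Ne} G. Nenashev, A note on Fr\"oberg's conjecture for forms of equal degrees, \emph{C. R. Math. Acad. Sci. Paris} \textbf{355} (2017).
\bibitem{OAI} OpenAI, \emph{Commuting division-coefficient forms and the Artinian Eisenbud--Green--Harris conjecture}, and \emph{The Artinian lex-plus-powers Betti theorem}, preprints, 2026.
\bibitem{PP} G. Pareschi and M. Popa, Regularity on abelian varieties I, \emph{J. Amer. Math. Soc.} \textbf{16} (2003).
\bibitem{PS} I. Peeva and M. Stillman, Open problems on syzygies and Hilbert functions, \emph{J. Commut. Algebra} \textbf{1} (2009).
\bibitem{St} R. Stanley, Weyl groups, the hard Lefschetz theorem, and the Sperner property, \emph{SIAM J. Algebraic Discrete Methods} \textbf{1} (1980).
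\end{thebibliography}
\end{document}
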